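\documentclass[10pt,letterpaper]{article}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\Oh}[1]{\mathcal{O}(#1)}

\begin{document}

\title{\textbf{Short Flip Sequences in Outerplane Graphs:\\ A $(\frac43+\eps)$-Approximation for Rotation Distance}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Short flip sequences between two triangulations of a convex polygon are studied. The length of a shortest one is the rotation distance between two binary trees. It is NP-hard to compute, and the best approximation ratio in the literature is $2$. It is proved that for every $\eps>0$, the ratio $\frac43+\eps$ is achieved by a deterministic polynomial-time algorithm. More precisely, if the triangulations are at distance $d$ and differ in $m$ diagonals, then a sequence of at most $2d-m+\eps m$ flips is found. The proof rests on two results of independent interest. First, a set of flips can be put in a valid order whenever it satisfies two local counting conditions. Second, polygons that gain and lose vertices, and occasionally split and merge, can be kept triangulated with $\frac32$ flips per change, after the changes are reordered.\\[1ex]
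\textbf{keywords:} triangulation, outerplane graph, diagonal flip, rotation distance, approximation algorithm
\end{abstract}

\section{Introduction}

Let $P$ be a convex polygon with $n\geq4$ vertices. A \emph{chord} is a segment between two vertices; it is either an \emph{outer edge} or a \emph{diagonal}. A \emph{triangulation} of $P$ consists of the outer edges and a maximal set of non-crossing diagonals. Thus it is a maximal outerplane graph with a prescribed outer cycle. A \emph{flip} removes a diagonal and inserts the other diagonal of the resulting quadrilateral. The \emph{flip distance} $d$ between triangulations $T_1$ and $T_2$ is the minimum number of flips that turn $T_1$ into $T_2$. Throughout, $m$ is the number of diagonals of $T_2$ that are not in $T_1$. A flip is a rotation in the dual tree, so $d$ is also the \emph{rotation distance} between two binary trees.

Culik and Wood \cite{CW} asked in 1982 how to compute this distance. Sleator, Tarjan and Thurston \cite{STT} showed that its maximum is $2n-10$ for large $n$, and Pournin \cite{Pournin} extended this to all $n>12$. Li and Xia \cite{LX} compute it in time $3.82^d\,n^{\Oh{1}}$, and Dorfer \cite{Dorfer} recently proved that the problem is NP-hard. The elementary bounds $m\leq d\leq 2m$ give an approximation ratio of $2$; see Cleary and St.~John \cite{CS}. Li and Zhang \cite{LZ} obtained a ratio below $2$ for triangulations of bounded degree, and the ratio $1.97$ for triangulations without internal triangles. Dorfer \cite{Dorfer} records as open the question of whether any ratio below $2$ is possible in general.

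Bose, Czyzowicz, Gao, Morin and Wood \cite{BCGMW} studied simultaneous flips in a Hamiltonian plane triangulation by viewing it as a pair of maximal outerplane graphs. We use this correspondence in the other direction, as in \cite{STT}. The two given triangulations are glued into a sphere, which is cut into small cells by planar separators. The cells cannot be treated independently, because diagonals that are far apart on the sphere may cross in $P$, and because a shortest sequence may use many diagonals that join different cells. We show that the first kind of interaction has a short description, and that the second can be removed at a price of one flip per diagonal. The outcome is a polynomial-time algorithm that finds a sequence of length at most
\[
\min\{2d-m+\eps m,\;2m\}\;\leq\;(\tfrac43+\eps)\,d .
\]

In Section~\ref{sec:basics} we give local conditions under which an unordered set of flips can be executed. Section~\ref{sec:fill} shows how to keep changing polygons triangulated with $\frac32$ flips per change; this constant is the source of the ratio $\frac43$. In Section~\ref{sec:cut} the sphere is cut along curves of length $\Oh{\log n}$. In Section~\ref{sec:cells} a shortest flip sequence is rearranged so that every curve spans a triangulated disc and no flip passes through a disc. A curve of length $\Oh{\log n}$ has only polynomially many such discs, and in Section~\ref{sec:algorithm} they are chosen by dynamic programming.

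Several ideas are borrowed. The view of a flip sequence as a stack of tetrahedra is from \cite{STT}, and our discs imitate the normal surfaces of Haken \cite{Haken}. The recursive division follows Frederickson \cite{Frederickson}. Paying a little at each level to obtain short cuts is in the spirit of Adamaszek and Wiese \cite{AW}, and bounding the states along a curve by a Catalan number is in the spirit of Dorn et al.\ \cite{DPBF}.

\section{Basics}\label{sec:basics}

We begin with some standard facts.

\begin{lemma}[\cite{STT}]\label{lem:stt}
\textup{(a)} Any set of chords with a common end $v$ can be introduced into a triangulation by flipping, once each, the diagonals that cross them. Every inserted diagonal is incident to $v$.\\
\textup{(b)} $m\leq d\leq2m$, and a sequence of at most $2m$ flips can be found in polynomial time.\\
\textup{(c)} A shortest sequence never flips a common diagonal of $T_1$ and $T_2$. Consequently it never reinserts a diagonal that it has removed.
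\end{lemma}

\begin{proof}
For (a), repeatedly flip the first diagonal met from $v$ along a missing chord. For (b), cut $P$ along the common diagonals, and in each piece turn both triangulations into the same fan. The first claim in (c) is \cite[Lemma~3]{STT}, and the second follows by applying it to subsequences.
\end{proof}

Since a general sequence may use a chord several times, we give each chord an unlimited supply of \emph{copies}. A \emph{tile} is a triangle on the vertices of $P$, with a copy chosen for each of its sides. A \emph{move} is a flip, with a copy chosen for each of the six chords of its quadrilateral. A move \emph{consumes} two tiles, \emph{produces} two tiles, and \emph{removes} one copy.

\begin{lemma}\label{lem:order}
Choose a copy for every edge of $T_1$ and for every edge of $T_2$, so that both become sets of tiles. Let $M$ be a finite set of moves such that:\\
\textup{(1)} the tiles of $T_1$ together with those produced by $M$ form the same multiset as the tiles of $T_2$ together with those consumed by $M$, and\\
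\textup{(2)} no copy is removed twice, and no copy chosen for $T_2$ is removed.\\
Then a sequence of at most $|M|$ flips from $T_1$ to $T_2$ can be found in polynomial time.
\end{lemma}

\begin{proof}
We use induction on $|M|$. If every tile of $T_1$ is in $T_2$, there is nothing to do. By (1), each tile $\tau\in T_1\setminus T_2$ is consumed by some move. Choose one, and let $\tau$ point to its neighbour in $T_1$ across the copy removed by that move. By (2), this neighbour is not in $T_2$. The dual of $T_1$ is a tree, so two tiles point to each other. Their moves remove the same copy, and hence coincide. This move consumes both tiles. Perform it and delete it from $M$. Adjacent tiles still agree on their common side, and (1) and (2) still hold.
\end{proof}

Condition (1) is the balance condition behind the lower bounds in \cite{STT,MT}. The examples of Wang \cite{Wang} show that it does not suffice by itself.

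\section{Triangulating Polygons that Change}\label{sec:fill}

A \emph{void} is a convex polygon spanned by at least three vertices of $P$. Fix a set $X$ of vertices of $P$. A \emph{history} is a sequence of steps acting on a collection of voids. The collection is empty at the start and at the end, and between steps every void has at least two vertices in $X$. There are three kinds of step.
\begin{itemize}
\item The \emph{birth} of $v$ attaches a triangle $pvq$ to the outside of a side $pq$ of a void. Here $v\notin X$, and $p$ and $q$ are not both in $X$. It consumes the side $pq$ and produces the sides $pv$ and $vq$.
\item The \emph{death} of $v$ is the reverse of a birth.
\item A \emph{special step} consists of $\Oh{1}$ operations, each of which splits a void along a diagonal, merges two voids lying on opposite sides of a common side, or creates or discards a triangular void. It \emph{touches} the vertices of these diagonals, sides and triangles. We regard it as consuming all sides at the touched vertices, and producing all sides that are at those vertices afterwards.
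\end{itemize}
In this section, separate occurrences of a vertex or side, in different voids or after an absence, count as different.

A \emph{reordering} is an order of the steps in which the special steps keep their order, and every side is produced before it is consumed. A reordering is again a history. Indeed, it is reached by exchanging consecutive steps that share no side, and such steps commute. A death always leaves at least three vertices, namely two in $X$ and one of $p,q$ outside $X$. (Different voids are allowed to overlap.)

A \emph{filling} of a history keeps every void triangulated. Triangles are inherited through each step, and flips may be made between operations. The chord cut by a death or a split must be present when it is needed. The \emph{cost} is the number of flips. The purpose of this section is to prove the following.

\begin{theorem}\label{thm:fill}
Every history with $s$ special steps and $t$ other steps has a reordering with a filling of cost at most $\frac32t+\Oh{s^4}$.
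\end{theorem}

A birth or death inside a fan costs one flip. So we cover each void by a few fans, and count how often a side must pass from one fan to another. Read each void anticlockwise, and call this direction \emph{left to right}.

\paragraph{Episodes.}
After each special step, \emph{release} the sides it produced, one at a time. After each release, perform births and deaths for as long as there is one whose input sides are present and are not awaiting release. These steps form an \emph{episode}. There are $\Oh{s}$ episodes.

Every step of an episode consumes the released side or a side produced in that episode, since otherwise it would have been performed earlier. Hence the episode changes a single growing interval of the boundary of one void. This interval stays between consecutive vertices of $X$. Let $\ell$ and $r$ be its final ends. A vertex that is born or dies in the episode is
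\begin{itemize}
\item \emph{transient} if it does both,
\item \emph{new} if it is born and survives, and
\item \emph{left-old} or \emph{right-old} if it was present at the start, according to its position relative to the released side.
\end{itemize}
The left-old vertices die from right to left, and the right-old vertices die from left to right.

\paragraph{The sweep.}
We order each episode by moving a \emph{cursor} along the vertices from $\ell$ to $r$, starting at the left end of the released side. Sides to the left of the cursor are \emph{read}, and the others are \emph{unread}. Repeatedly read the first unread side.
\begin{itemize}
\item If a birth of the episode consumes it, perform the birth. The cursor stays, and both output sides are unread.
\item If a death of the episode consumes it together with the preceding side, perform the death. The cursor moves back, and the output side is unread.
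\item Otherwise the cursor advances over it.
\end{itemize}
No step ever has all its inputs among the read sides, so the episode is complete when the cursor reaches $r$. Four properties will be used.
\begin{enumerate}
\item[(A)] When the cursor first arrives at a new vertex, nothing to its left changes again in the episode. In particular, all left-old vertices are dead.
\item[(B)] When the side to the right of a right-old vertex is read, that vertex dies. (Otherwise no further step could occur.)
\item[(C)] An unread side produced in the episode, other than the first unread side, is the right output of the birth of its left end.
\item[(D)] The \emph{period} of a vertex $v$ runs from its birth until the right output of that birth is read. Every step in the period takes place to the left of $v$, and follows the birth of $v$ in every reordering.
\end{enumerate}

\paragraph{Marks.}
Let $v_0$ be the first new vertex born in an episode. A new vertex is \emph{early} if it is born before the last left-old vertex dies. By (A), each early vertex is born to the left of all previous new vertices.

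The \emph{initial marks} are the vertices touched by special steps, the ends of released sides, and, for each episode, $\ell$, $r$, $v_0$, and the leftmost right-old vertex alive at the birth of $v_0$. The \emph{marks} are obtained by closing this set under the following rules, applied within each episode. Here and above, a vertex that does not exist is ignored.
\begin{enumerate}
\item[(M1)] When a left-old mark dies, mark the leftmost living new vertex.
\item[(M2)] When a left-old mark dies, or the cursor first arrives at a new mark, mark the leftmost living right-old vertex.
\item[(M3)] For each new mark $u$, mark the first early vertex at or to the right of $u$.
\end{enumerate}
A vertex is a mark for its whole life. No mark is transient.

\begin{lemma}\label{lem:marks}
The number $K$ of marks is $\Oh{s^2}$.
\end{lemma}

\begin{proof}
No right-old vertex dies between the birth of $v_0$ and the arrival of the cursor at $v_0$. So during that time (M2) yields an initial mark. Disregard initial marks as results. Then a left-old mark yields at most one mark at its death, by (M1) or (M2). A new mark yields at most one mark in the episode of its birth: by (M2) if it is to the right of $v_0$, and by (M3) otherwise. An early mark yields nothing further in that episode.

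A result of (M1) is early, so it can only act in a later episode. A result of (M2) is right-old, so it can only act in an earlier episode, by (M2) or (M3). Suppose that a result $x$ of (M2) yields $q$ by (M3). If an initial mark lies in the interval $[x,q]$ at the end of that episode, then this initial mark also yields $q$. Otherwise the interval stays unchanged until the episode in which $x$ dies. It contains neither $\ell$, nor $r$, nor an end of the released side of that episode. Hence $q$ is right-old like $x$. Being early too, $q$ yields nothing.

Thus the marks are covered by $\Oh{s}$ chains that start at initial marks. Each chain moves forwards through the episodes, then backwards, and then stops. So each has length $\Oh{s}$.
\end{proof}

Divide each episode into \emph{phases} at the deaths of left-old marks and at the first arrivals of the cursor at new marks. There are $\Oh{s^2}$ phases altogether. The \emph{hub} is the last mark at or to the left of the cursor that is not right-old. It is constant during a phase. A new or transient vertex is \emph{delayed} if some phase ends during its period.

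\begin{lemma}\label{lem:sweep}
The sweep has a filling whose cost is at most $t+\Oh{s^4}$, plus $1$ for each right-old vertex, $1$ for each delayed new vertex, and $2$ for each delayed transient vertex.
\end{lemma}

\begin{proof}
We give every side $xy$, with $x$ on the left, an \emph{apex} $a\neq y$. The triangulation contains the triangle $axy$, unless $a=x$. A \emph{block} is a maximal interval of sides with the same apex. It is \emph{parked} if its apex is its left end. There will always be $\Oh{s^2}$ blocks. The diagonals that do not belong to the triangles $axy$ join apexes or ends of blocks, so they also number $\Oh{s^2}$.

Suppose that $j$ consecutive sides are given a new common apex $h$, and that the required triangles again have disjoint interiors. This costs $j+\Oh{s^2}$ flips. To see this, first introduce the required edges at $h$ by Lemma~\ref{lem:stt}(a), and then correct the remaining $\Oh{s^2}$ diagonals by Lemma~\ref{lem:stt}(b). We say that these $j$ sides \emph{pay}.

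The \emph{resting apex} of $xy$ is the last mark at or to the left of $x$. Between episodes every side has its resting apex. Since a special step only touches marks, it costs $\Oh{s^2}$ flips among the marks, and preserves this state. During a phase we maintain the following arrangement, from left to right.
\begin{enumerate}
\item[(i)] The read sides have their resting apexes.
\item[(ii)] Next come the unread sides that were produced in this phase or will be read in it. Their apex is the hub.
\item[(iii)] Each remaining block either is parked, or has as its apex $\ell$ or a new mark, at or to the left of the hub. Among blocks of the second kind, the apex moves left as the block moves right.
\end{enumerate}
The chords required by (i)--(iii) span nested or internally disjoint intervals, so they do not cross. By (i) and (ii), a birth or death within a phase takes place in the fan of the hub and costs at most one flip. It remains to pass from one phase to the next.

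Suppose that a phase ends with an arrival at a new mark. By (A), its hub is $\ell$ or is new. The unread sides produced in the phase keep their apex, and join (iii).

Suppose instead that it ends with the death of its hub. Consider the unread sides produced in the phase, other than the one about to be consumed. Divide them into intervals according to the phase in which they will be read, and park each interval. The dying hub then has $\Oh{s^2}$ edges, so its death costs $\Oh{s^2}$. Give the side produced by this death the next hub as its apex. Each division point is the right end of the last previously existing side read in some phase. Hence only $\Oh{s^2}$ intervals are ever parked.

At the start of each phase, make the hub the apex of every existing side that will be read in the phase. This never divides a parked block. For the blocks parked above, this is true by construction. For the blocks of right-old vertices, it follows from (B) and (M2). So (i)--(iii) are restored, and at the end of the episode every side has its resting apex.

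The $\Oh{s^2}$ terms sum to $\Oh{s^4}$. We count the payments. The side to the right of a right-old vertex pays once. A side produced in the episode pays only if it is unread at the end of a phase. It then pays at most twice: when it is parked, and at the start of the phase in which it is read. By (C), with at most one exception per phase, it is the right output of a delayed vertex $x$.

It remains to show that if $x$ is new and this side is parked, then the second payment is not made. Such an $x$ is early. By (M1), the left end of some side parked at the same moment is a mark at or to the left of $x$. Let $u$ be the last such mark. No mark is born later between $u$ and $x$, since (M3) would then give an early mark in $(u,x]$, and that mark would already be alive. So all the sides from $u$ up to the right output of $x$ are read in the phase that starts with the arrival at $u$. They are therefore parked with apex $u$, which is the hub of that phase.
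\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fill}]
Apply Lemma~\ref{lem:sweep}, and also its mirror image, in which the sweep runs from right to left and has its own $K'=\Oh{s^2}$ marks. The two sweeps have the same episodes.

We claim that $\Oh{KK'}$ vertices are delayed in both. Let $v$ be such a vertex, and not a mark of either sweep. Its period in the first sweep contains the birth or death $E$ of a mark. (If the cursor first arrives at a mark during the period, then that mark was born during the period.) Likewise its period in the second sweep contains the birth or death $E'$ of a mark of that sweep. Suppose that two vertices have the same pair $(E,E')$. Their periods in the first sweep overlap, so one of them, $v'$, is born in the period of the other, $v$. By (D), $v'$ is to the left of $v$, and is born after $v$ in the second sweep too. Their periods in the second sweep also overlap, so $v'$ is to the right of $v$. This contradiction proves the claim.

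Now average the two costs. Apart from $t+\Oh{s^4}$, each episode contributes $\frac12$ for each left-old, right-old or new vertex, and $1$ for each transient vertex. This is $\frac12$ for each birth and each death.
\end{proof}

\section{Cutting the Sphere into Cells}\label{sec:cut}

Glue two copies of $P$ along their boundaries to form a sphere. Draw $T_1$ in the \emph{upper} copy and $T_2$ in the \emph{lower} copy. The result is a plane graph $G$ with $2n-4$ triangular faces and a Hamiltonian cycle $H$ along the equator. A common diagonal gives two parallel edges.

A \emph{curve} is a simple closed curve that follows a cycle of $G$, possibly of length two. It passes through the vertices of the cycle, and runs beside each edge, inside one of the two adjacent faces. Its \emph{length} is that of the cycle. A \emph{frame} is a set of curves that meet only at vertices, such that no curve has points on both sides of another. Two points are in the same \emph{cell} if no curve separates them. The cells are the nodes of a tree whose edges are the curves.

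A face of $G$ belongs to the cell containing its centre. A cell with no faces is \emph{thin}. For a cell $Z$, let $\beta_Z$ be the total length of the curves bounding $Z$, and let $X_Z$ be the set of their vertices. Let $V_Z$ consist of $X_Z$ and the vertices of the faces of $Z$. Let $X$ be the set of all vertices on curves.

\begin{theorem}\label{thm:frame}
Let $0<\eps<1$ and $\rho:=(2/\eps)^{16}$. In polynomial time one can apply $\Oh{\eps n}$ flips to $T_1$ and $T_2$, and find a frame for the resulting pair, such that:\\
\textup{(a)} every cell $Z$ satisfies $X\cap V_Z=X_Z$ and $\beta_Z=\Oh{\eps^{-1}\log n}$,\\
\textup{(b)} a cell $Z$ that is not thin has at most $\rho$ faces, and $\beta_Z\leq3\rho$, and\\
\textup{(c)} $\sum_Z\beta_Z^8=\Oh{\eps n}$.\\
The implied constants are absolute.
\end{theorem}

We use the theorem of Lipton and Tarjan \cite{LT}: an $N$-vertex planar graph with non-negative vertex weights has $\Oh{\sqrt N}$ vertices, computable in polynomial time, whose deletion leaves components with at most $\frac23$ of the total weight. By repetition, $\frac23$ can be replaced by $\frac16$, for two weight functions at once.

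\begin{proof}
A \emph{region} is a set of faces that is connected through shared edges. A \emph{border edge} of a region has exactly one of its faces in the region. Starting with the set of all faces, we recursively divide every region $R$ with $|R|>\rho$. Let $b$ be its number of border edges, and put
\[
\lambda:=\min\{|R|^{1/16},\,\eps^{-1}\log_2 n\}\geq2,\qquad k:=\lambda^2+b .
\]

\emph{One division.} The vertices of $R$ that are on no border edge form at most $b+1$ paths of $H$, and have total degree at most $3|R|$. Divide these paths greedily into $\Oh{k}$ \emph{segments}, each of which is a single vertex or has total degree at most $|R|/k$. Each of the at most $b$ other vertices of $R$ is a segment by itself. Contract the segments. Weight each vertex by its number of faces in $R$, and also by its number of border edges. Select $\Oh{\sqrt k}$ segments whose deletion leaves components with at most $\frac16$ of either weight.

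For each selected segment with at least three vertices, and with ends $u$ and $w$, introduce the chord $uw$ in both hemispheres by Lemma~\ref{lem:stt}(a) at $u$. Only faces of $R$ change, and every new edge is incident to $u$. No vertex other than $u$ and $w$ gains degree. Afterwards the interior vertices of the segment have no neighbours outside it. In total this takes $\Oh{|R|/\sqrt k}=\Oh{|R|/\lambda}$ flips.

Let $S$ be the set of ends of selected segments. Cut $R$ along the $\Oh{\sqrt k}$ edges with both ends in $S$. The resulting regions $R_i$ are the children of $R$. Either a child is a single face, or each of its faces has a vertex outside $S$. In the second case all these vertices lie in one of the components, or in one selected segment. Hence $|R_i|\leq|R|/2$, and $R_i$ has $b_i\leq b/3+\Oh{\sqrt k}$ border edges. Since $\sqrt k\leq\lambda+\sqrt b$, there is an absolute constant $c$ such that
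\begin{equation}\label{eq:border}
b_i\leq b/2+c\lambda\qquad\text{and}\qquad\textstyle\sum_ib_i\leq2b+c\lambda .
\end{equation}

\emph{Totals.} For each $j$, the regions with $2^j\leq|R|<2^{j+1}$ are pairwise disjoint. Summing over divided regions therefore gives $\sum|R|=\Oh{n\log n}$ and $\sum|R|^{15/16}=\Oh{n\rho^{-1/16}}=\Oh{\eps n}$. So $\sum|R|/\lambda=\Oh{\eps n}$, which bounds the number of flips, and also $\sum\lambda^8=\Oh{\eps n}$. By \eqref{eq:border}, every region has $b=\Oh{\eps^{-1}\log n}$, and
\[
\textstyle\sum_ib_i^8\leq(b/2+c\lambda)^7(2b+c\lambda)\leq b^8/2+\Oh{\lambda^8}.
\]
Hence the sum of $b^8$ over all regions is $\Oh{\eps n}$.

\emph{The frame.} The faces outside a region $R$ fall into maximal regions. Each of these has a connected complement, and so is bounded by a cycle. Draw a curve along each such cycle, slightly inside $R$, and draw the curves of descendants further inside than those of ancestors. These curves form a frame.

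An undivided region gives one cell, which is bounded by its own curves and satisfies (b). A vertex of this region that is not on its border lies on no curve, so $X\cap V_Z=X_Z$. Every other cell is thin, and is bounded by curves of one divided region and of its children. For such a cell, $\beta_Z\leq3b+c\lambda$, and the sum of $\beta_Z$ over all the thin cells of that region obeys the same bound. This proves (a) and (c).
\end{proof}

\section{Flipping within Cells}\label{sec:cells}

In this section $T_1$, $T_2$ and a frame are fixed, with $X\cap V_Z=X_Z$ for every cell $Z$.

Regard the cycle of a curve $C$ as an abstract polygon. An \emph{interface} for $C$ consists of the following data.
\begin{itemize}
\item A triangulation $\Delta_C$ of this polygon. If $C$ has length two, then $\Delta_C$ is a single edge, which stands for both edges of the cycle.
\item For each triangle of $\Delta_C$, a direction from one of the two cells at $C$ to the other.
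\item For each edge of $\Delta_C$, one of these two cells, to which the edge is \emph{charged}.
\end{itemize}
The edges of $\Delta_C$ are distinct chords of $P$, which may cross in $P$. A curve of length $j$ has $2^{\Oh{j}}$ interfaces. We also charge each diagonal of $T_2$, once and for all, to the cell of one of its two lower faces.

Suppose that the curves bounding $Z$ have interfaces. The \emph{inputs} of $Z$ are its upper faces and the triangles directed into $Z$. The \emph{outputs} are its lower faces and the triangles directed out of $Z$. The \emph{ports} are the edges of its faces and the edges of $\Delta_C$ for each bounding curve $C$. A \emph{solution} for $Z$ consists of a set of moves and a copy for each port, such that:
\begin{enumerate}
\item[(S1)] ports that stand for the same edge of $G$ have the same copy;
\item[(S2)] the inputs and the produced tiles form the same multiset as the outputs and the consumed tiles;
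\item[(S3)] for each copy, the number of moves that remove it, plus the number of its ports that are charged to $Z$, is at most one.
\end{enumerate}

\begin{lemma}\label{lem:glue}
Given interfaces for all curves, and solutions for all cells with $L$ moves in total, a sequence of at most $L$ flips from $T_1$ to $T_2$ can be found in polynomial time.
\end{lemma}

\begin{proof}
Take disjoint sets of copies for the different cells. For each edge of each $\Delta_C$, link the copies that it receives in the two cells at $C$. The cells form a tree, and each curve carries at most one link per chord. So the links form a forest. A component with $j$ copies has $j-1$ links, each charged at one end. By (S3), it therefore accounts for at most one removal or charged diagonal of $T_2$.

Identify the copies in each component. Every curve that separates the two faces at an edge of $G$ follows that edge. So by (S1) the edge now has a single copy. The triangles of the interfaces cancel when (S2) is summed over the cells. Hence Lemma~\ref{lem:order} applies.
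\end{proof}

The main result of this section is a converse.

\begin{theorem}\label{thm:cells}
There are interfaces for all curves, and solutions for all cells, with at most $2d-m+\Oh{\sum_Z\beta_Z^8}$ moves in total. The solution for $Z$ has $\Oh{|V_Z|^2+\beta_Z^8}$ moves.
\end{theorem}

Fix a shortest flip sequence. By Lemma~\ref{lem:stt}(c), each diagonal is present during a single interval of time. Exactly $d-m$ of the diagonals used are in neither $T_1$ nor $T_2$; call them \emph{extra}. A \emph{moment} is a time before or after a flip, or halfway through it, between the removal and the insertion. We first move the curves along with the sequence. We then discard the extra diagonals that are in their way, and finally triangulate the resulting holes by Theorem~\ref{thm:fill}.

\paragraph{Moving the curves.}
We maintain a set of simple closed curves, called \emph{loops}, which is initially the frame. Loops meet only at vertices, and no loop has points on both sides of another. Their edges in the upper hemisphere are \emph{arcs}. Each arc is drawn close to a chord, to which it is \emph{parallel}. The lower hemisphere never changes. The complement of the loops is coloured by cells, so that crossing a loop descended from $C$ switches between the two cells at $C$.

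List the arcs that cross a diagonal $f$, in order along $f$. We say that $f$ is \emph{reducible} if two consecutive arcs belong to the same loop, or if an end of $f$ lies on the loop of the arc nearest to that end. Let these arcs be $yz$ and $y'z'$, with $y$ and $y'$ on the same side of $f$. In the second case, let $y'=z'$ be the end of $f$.

A \emph{surgery} replaces $yz$ and $y'z'$ by arcs $yy'$ and $zz'$, obtained by following the old arcs and the part of $f$ between them. This splits the loop in two. A resulting loop with only one vertex is discarded. The polygon $Q=yzz'y'$, which may be degenerate, takes the colour found beyond the old arcs. The part of $f$ that we followed crosses no loop, so the loops remain non-crossing.

Halfway through each flip, perform surgeries along the diagonal about to be inserted, until it is irreducible. Each surgery reduces its number of crossings.

\begin{lemma}\label{lem:cross}
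While a diagonal is present, the number of arcs crossing it is constant. For diagonals of $T_1$ and $T_2$ this number is zero.
\end{lemma}

\begin{proof}
Every diagonal is irreducible when it appears. Let $g$ be present and irreducible at a surgery along $f$, and note that $g$ does not cross $f$. Suppose that $g$ crosses $yz$, say on the same side of $f$ as $y$. By irreducibility, $g$ neither crosses $y'z'$ nor ends at $y'$. So it leaves $Q$ across $yy'$, and $yy'$ takes the place of $yz$ in its list. The same applies to $y'z'$. If $g$ crosses neither old arc, then it crosses neither new arc. Since loops only split, $g$ remains irreducible. This proves the first claim.

No arc crosses $T_1$ initially. Suppose that a diagonal $f$ of $T_2$ is irreducible, and is crossed by a loop. This loop crosses $f$ twice or contains an end of $f$, since the ends of $f$ are joined by a lower edge of $G$ that no loop crosses. So some loop has two points $p,q$ on $f$ that are not both ends of $f$. Choose such a pair with the segment $pq$ minimal. As $f$ is irreducible, an arc crosses $f$ between $p$ and $q$. By minimality, its loop meets the closed segment $pq$ only once. This loop separates $p$ from $q$, contradicting the fact that loops do not cross.
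\end{proof}

The loops descended from a curve $C$, together with the polygons $Q$ of their surgeries, dissect the abstract polygon of $C$. Triangulate each $Q$. By Lemma~\ref{lem:cross}, at the end every loop $L$ projects to a cycle or a single edge of $T_2$. So it bounds a convex polygon $Q_L$, possibly degenerate, which is triangulated by $T_2$. All these triangles form a triangulation $\Delta_C$. The number of surgeries for $C$ is linear in its length, since each one either contributes a triangle or destroys a loop of length two made by an earlier surgery.

Each triangle of a surgery is \emph{transferred} from its old colour to its new one. At the end, transfer each triangle $\tau$ of $T_2$ along the path in the tree from its upper colour to its lower colour. A route from the upper copy of $\tau$ to the equator, and back to the lower copy, crosses $L$ an odd number of times if and only if $\tau\subseteq Q_L$. Two loops descended from $C$ share at most two vertices, so this holds for at most one of them. Hence the triangles transferred across $C$ are exactly those of $\Delta_C$, once each. This defines their directions.

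\begin{lemma}\label{lem:persist}
An edge of $\Delta_C$ is parallel to an arc at all times between the transfers of its two triangles. For an upper edge of the cycle, the same holds from the start until the transfer of its triangle. For a lower edge, it holds from that transfer until the end. If $C$ has length two, it holds throughout.
\end{lemma}

\begin{proof}
There is nothing to prove for a diagonal of a polygon $Q$ or $Q_L$, or for a lower edge whose triangle is transferred at the end. In every other case the edge is represented by an arc when the stated interval begins. An arc disappears only when the adjacent triangle within its loop is transferred, or when its loop has length two. In the second case there is no such triangle left to transfer. Finally, a loop consisting of one arc and one lower edge admits no surgery, and survives to the end.
\end{proof}

Here an outer edge of $P$ counts as upper or lower according to the hemisphere in which $C$ runs beside it.

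\paragraph{Dropping diagonals.}
Let $\Gamma_Z$ be the set of chords with both ends in $X_Z$, and let $\Gamma:=\bigcup_Z\Gamma_Z$. First \emph{drop} every diagonal that is crossed by an arc while it is present. Edges that are not dropped are \emph{kept}. A chord is \emph{free} at a moment if it crosses no kept diagonal that is present. Repeat the following for as long as it has an effect: if $\gamma\in\Gamma$ is free at two moments, drop all diagonals that cross $\gamma$ and are present only between those moments. Then:
\begin{enumerate}
\item[(D1)] only extra diagonals are dropped;
\item[(D2)] each chord of $\Gamma$ is free during a single, possibly empty, interval of time;
\item[(D3)] whenever a dropped diagonal is present, it is crossed by an \emph{obstacle}, that is, by a free chord that is in $\Gamma$.
\end{enumerate}
For (D3), note that the chord of an arc is free and is in $\Gamma$.

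Let $D$ be the changing dissection of $P$ by the kept diagonals and the chords of the arcs. Each face of $D$ has a colour $Z$. Its vertices lie in $V_Z$, because this is true initially and surgeries preserve it. A face is \emph{solid} if it is a triangle of the current triangulation with three kept sides. Halfway through a flip, we require it to be a triangle both before and after. All other faces are voids. There are no voids at the start or at the end.

\begin{lemma}\label{lem:void}
Between flips, every void has an arc along one of its sides, or has an obstacle as a diagonal.
\end{lemma}

\begin{proof}
Otherwise all its sides are kept edges. Not being solid, it contains a dropped diagonal. An obstacle for that diagonal crosses no side of the void, and so is a diagonal of it.
\end{proof}

Call a flip from $e$ to $f$ \emph{intact} if both triangles at $e$ are solid, no arc is parallel to $e$, and $f$ is kept. It involves no surgery, and is a flip of $D$ within one colour. Every other flip changes $D$ in three stages: $e$ is deleted if it is kept, the surgeries are performed, and $f$ is inserted if it is kept.

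\begin{lemma}\label{lem:history}
The voids of colour $Z$ undergo a history with $\Oh{\beta_Z^2}$ special steps. Each birth or death is the deletion or insertion of a kept diagonal in a flip that is not intact.
\end{lemma}

\begin{proof}
A surgery splits at most two triangles from a void, transfers them, and merges them with the voids beyond. It is one special step for each of its two colours. This gives $\Oh{\beta_Z}$ special steps.

Consider the deletion of a kept diagonal $e$. If $e$ is parallel to an arc, then at most two solid faces become voids, and $e\in\Gamma_Z$ for their colours $Z$. Otherwise two faces of some colour $Z$ merge into a void. This is a birth if exactly one of them is solid, its third vertex is not in $X$, and $e\notin\Gamma_Z$. All other cases are special steps, and we count them.

By Lemma~\ref{lem:void}, a void at $e$ has a vertex of $X$ that is not on $e$. If both faces have such a vertex, then the chord joining these vertices is in $\Gamma_Z$, and becomes free. If both faces are solid, then $f$ is dropped. Its obstacle crosses none of the four kept sides of the quadrilateral, and so equals $e$. In this case, and in every remaining case, $e\in\Gamma_Z$.

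Insertions are symmetric, with one addition: two solid faces may also arise when $e$ is kept and was parallel to an arc. Then again $e\in\Gamma_Z$. Each chord of $\Gamma_Z$ is removed or inserted at most twice, and by (D2) its freeness changes at most twice. This gives the bound.

Between flips, every void has two vertices in $X$ by Lemma~\ref{lem:void}. A void formed by a deletion or a surgery contains an earlier void or both ends of a chord of $\Gamma$. So the same is true between all steps.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cells}]
Apply Theorem~\ref{thm:fill} to the history of each colour $Z$. The moves of $Z$ will be the flips of this filling, and the intact flips of colour $Z$. Each chord on $V_Z$ is deleted or inserted as a kept diagonal at most twice, so $Z$ has $\Oh{|V_Z|^2+\beta_Z^8}$ moves.

\emph{The total.} Let $d_1$ be the number of flips in which exactly one of the two diagonals is dropped. By (D1), $d_1\leq2(d-m)$. There are at most $d-d_1$ intact flips.

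Suppose that $e$ and $f$ are both kept but the flip is not intact. If an arc is parallel to $e$, then a surgery takes place. Otherwise a side of the quadrilateral is dropped. Its obstacle at the halfway moment crosses $e$ or $f$, so the freeness of a chord of $\Gamma$ changes. Hence there are $\Oh{\sum\beta_Z^2}$ such flips. Thus all the histories together have at most $d_1+\Oh{\sum\beta_Z^2}$ births and deaths, and the number of moves is at most
\[
(d-d_1)+\tfrac32d_1+\Oh{\textstyle\sum\beta_Z^8}\;\leq\;2d-m+\Oh{\textstyle\sum\beta_Z^8}.
\]

\emph{Copies.} Take one copy for each maximal interval during which a chord is an edge of $D$. Take one for each maximal interval during which a chord is a diagonal of a void in a filling. Identify each copy with its successor when an edge of $D$ becomes a diagonal of a filling, or conversely. A copy that is flipped, or is an edge of $D$ at the end, has no successor. Since each copy has at most one successor, each class has at most one member of these two kinds. From now on, a copy means a class.

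By Lemma~\ref{lem:persist}, each port corresponds to a single interval of presence in $D$. This gives it a copy, and (S1) holds. For (S2), follow the solid faces of colour $Z$ in the original order, and the filling in its own order. Tiles enter and leave each process only through moves, inputs, outputs, and exchanges with the other process. Reordering does not alter which tiles are exchanged, so the exchanges cancel.

\emph{Charges.} The \emph{owner} of a copy is the cell in which it is removed, or the cell to which it is charged as a diagonal of $T_2$. If there is no such cell, choose any owner. Charge each edge of $\Delta_C$ to the cell at $C$ that is further, in the tree, from the owner of its copy. The owner then receives no interface charge for this copy. Any other cell receives at most one, from the curve that leads towards the owner. This proves (S3).
\end{proof}

\section{Short Flip Sequences Between Given Triangulations}\label{sec:algorithm}

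We now search for the solutions in Theorem~\ref{thm:cells}. The cells with faces have bounded size. The thin cells need the following lemma.

\begin{lemma}\label{lem:thin}
Given a thin cell $Z$ and interfaces for its curves, there is an algorithm that runs in time $2^{\Oh{\beta_Z}}$ and either returns a solution or fails. For the interfaces constructed in Theorem~\ref{thm:cells}, it returns a solution with no more moves than the one constructed there.
\end{lemma}

\begin{proof}
Treat ports that (S1) forces to agree as one port, adding their charges to $Z$. A \emph{state} records a set of \emph{held} triangles on $X_Z$ with disjoint interiors, the inputs and outputs already handled, and whether each port is waiting, open or closed. The held triangles are part of a triangulation of the convex polygon $X_Z$, so there are $2^{\Oh{\beta_Z}}$ states.

Each chord has a current copy, which is used by the held triangles and the open ports. To \emph{renew} a chord is to close its open ports and take a fresh current copy. The following transitions are allowed.
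\begin{itemize}
\item Open a waiting port, provided that the open ports on its chord then carry at most one charge.
\item Take in an unhandled input, or give out a held triangle as an unhandled output, provided that its three ports are open.
\item Renew a chord that is not a side of a held triangle.
\item Flip the common side of two held triangles and renew that side, provided that its open ports carry no charge.
\end{itemize}
Start with nothing held or handled, and with all ports waiting. Find a path with the fewest flips to a state in which nothing is held, everything is handled, and no port is waiting. The flips on such a path form a solution.

Consider the solution constructed in Theorem~\ref{thm:cells}. Since $V_Z\subseteq X$, the history of colour $Z$ has only special steps, and is not reordered. Follow it in time, holding the triangles of colour $Z$. Open each port when its interval of presence in $D$ begins. Renew a chord whenever it leaves $D$ within another colour. Ports that are open together on a chord have the same copy in the constructed solution, so (S3) shows that the conditions on charges are met. This is a path with the required number of flips.
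\end{proof}

\begin{theorem}\label{thm:additive}
For every $\eps>0$ there is a deterministic algorithm that, given triangulations $T_1$ and $T_2$ of a convex $n$-gon, finds a sequence of at most $2d-m+\eps m$ flips from $T_1$ to $T_2$. It runs in time $c_\eps\,n^{\Oh{1+1/\eps}}$, where $c_\eps$ depends only on $\eps$.
\end{theorem}

\begin{proof}
Assume that $\eps<1$. By Lemma~\ref{lem:stt}(c), both $d$ and $m$ add up over the pieces obtained by cutting along the common diagonals. So we may assume that there are none. Then $n=m+3\leq4m$.

Apply Theorem~\ref{thm:frame}. The modified pair has distance $d'\leq d+\Oh{\eps n}$, and differs in $m'\geq m-\Oh{\eps n}$ diagonals. For each cell $Z$, consider all $2^{\Oh{\beta_Z}}=n^{\Oh{1/\eps}}$ choices of interfaces for its curves. If $Z$ is thin, run the algorithm of Lemma~\ref{lem:thin}. Otherwise $|V_Z|$ and $\beta_Z$ are at most $3\rho$. In this case, search exhaustively for a smallest solution among those with $\Oh{\rho^8}$ moves, in time depending only on $\eps$.

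By dynamic programming on the tree of cells, choose one interface for each curve so that the solutions found have the fewest moves in total. By Theorem~\ref{thm:cells} and Theorem~\ref{thm:frame}(c), this total is at most $2d'-m'+\Oh{\eps n}$. Lemma~\ref{lem:glue} turns the solutions into a flip sequence between the modified triangulations. Together with the flips of Theorem~\ref{thm:frame}, this gives a sequence from $T_1$ to $T_2$ of length at most $2d-m+\Oh{\eps m}$. Now rescale $\eps$ by an absolute constant.
\end{proof}

\begin{theorem}\label{thm:main}
For every fixed $\eps>0$, the flip distance between triangulations of a convex polygon, and hence the rotation distance between binary trees, can be approximated within a factor $\frac43+\eps$ in deterministic polynomial time.
\end{theorem}

\begin{proof}
Return the shorter of the sequences given by Theorem~\ref{thm:additive} and Lemma~\ref{lem:stt}(b). Since $m\leq d$, its length is at most
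\[
\tfrac23(2d-m+\eps m)+\tfrac13(2m)\;\leq\;(\tfrac43+\eps)\,d .\qedhere
\]
\end{proof}

It remains open how far the ratio can be lowered. In our analysis, the only loss that does not vanish with $\eps$ comes from Theorem~\ref{thm:fill}, where each void is triangulated using its own vertices. A shortest sequence may instead join a void to a distant vertex. One way forward would be to admit a few such vertices into the interfaces.

\begin{thebibliography}{99}

\bibitem{AW} A.~Adamaszek and A.~Wiese. Approximation schemes for maximum weight independent set of rectangles. In \emph{Proc.\ 54th FOCS}, 400--409, 2013.

\bibitem{BCGMW} P.~Bose, J.~Czyzowicz, Z.~Gao, P.~Morin, and D.~R. Wood. Simultaneous diagonal flips in plane triangulations. \emph{J. Graph Theory}, 54(4):307--330, 2007.

\bibitem{CS} S.~Cleary and K.~St.~John. A linear-time approximation for rotation distance. \emph{J. Graph Algorithms Appl.}, 14(2):385--390, 2010.

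\bibitem{CW} K.~Culik II and D.~Wood. A note on some tree similarity measures. \emph{Inform. Process. Lett.}, 15(1):39--42, 1982.

\bibitem{Dorfer} J.~Dorfer. Flip distance between triangulations of convex polygons is NP-complete. arXiv:2602.22874, 2026.

\bibitem{DPBF} F.~Dorn, E.~Penninkx, H.~L. Bodlaender, and F.~V. Fomin. Efficient exact algorithms on planar graphs: exploiting sphere cut decompositions. \emph{Algorithmica}, 58(3):790--810, 2010.

\bibitem{Frederickson} G.~N. Frederickson. Fast algorithms for shortest paths in planar graphs, with applications. \emph{SIAM J. Comput.}, 16(6):1004--1022, 1987.

\bibitem{Haken} W.~Haken. Theorie der Normalfl\"achen. \emph{Acta Math.}, 105:245--375, 1961.

\bibitem{LX} H.~Li and G.~Xia. An $\mathcal{O}(3.82^k)$ time FPT algorithm for convex flip distance. \emph{Discrete Comput. Geom.}, 73(3):702--718, 2025.

\bibitem{LZ} M.~Li and L.~Zhang. Better approximation of diagonal-flip transformation and rotation transformation. In \emph{Proc.\ COCOON '98}, LNCS 1449, 85--94, 1998.

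\bibitem{LT} R.~J. Lipton and R.~E. Tarjan. A separator theorem for planar graphs. \emph{SIAM J. Appl. Math.}, 36(2):177--189, 1979.

\bibitem{MT} C.~Mathieu and W.~Thurston. Rotation distance using flows. arXiv:2409.17905, 2024.

\bibitem{Pournin} L.~Pournin. The diameter of associahedra. \emph{Adv. Math.}, 259:13--42, 2014.

\bibitem{STT} D.~D. Sleator, R.~E. Tarjan, and W.~P. Thurston. Rotation distance, triangulations, and hyperbolic geometry. \emph{J. Amer. Math. Soc.}, 1(3):647--681, 1988.

\bibitem{Wang} Z.~Wang. Flip distance and triangulations of a ball. arXiv:2205.11623, 2022.

\end{thebibliography}

\end{document}
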